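\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Hol}{\mathscr{O}}

\begin{document}

\title{Dynamics of generic vector fields \\ on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the foliation defined by a generic holomorphic vector field on a Stein manifold of dimension at least 2 is minimal, ergodic, and transversely rigid, and that its holonomy approximates every biholomorphic germ.  The same is true of a generic vector field without zeros.  Hence every Stein manifold carries a nonsingular holomorphic foliation by curves with all leaves dense.  We also confirm two predictions of Firsova: all leaves of a generic foliation are hyperbolic, and infinitely many of them are cylinders.  Complex time is essential for minimality.  For every automorphism of such a manifold, and for the real flow of every holomorphic vector field, the points whose orbits are not dense form a dense set.  This answers the holomorphic version of a question of Ulam in the negative.
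\end{abstract}

\maketitle

\section{Introduction and main theorem}
\label{sec:intro}

\noindent
The subject of this paper is the behaviour in complex time of a generic holomorphic vector field on a Stein manifold.  Nothing is assumed about the manifold except that it is connected and has dimension at least 2.  It could be $\C^n$, an affine algebraic manifold, or a bounded domain of holomorphy.

By classical work of Khudai-Verenov and Ilyashenko, a generic polynomial vector field on $\C^2$ of degree at least 2 has dense leaves and infinitely many complex limit cycles, and is topologically rigid (see \cite{IY2008}).  The proofs rest on the holonomy of the line at infinity.  It is a basic problem to decide whether such properties are generic on Stein manifolds, where there is no leaf at infinity (see \cite{Firsova2011} and \cite{Ilyashenko2008} for this circle of questions).  For entire vector fields on $\C^2$, Golenishcheva-Kutuzova and Kleptsyn proved that minimality and ergodicity are generic \cite{GK2008}, and Golenishcheva-Kutuzova found infinitely many cylindrical leaves \cite{G2006}.  In higher dimensions, Loray and Rebelo constructed nonempty open sets of minimal, ergodic, rigid foliations of projective space \cite{LR2003}.  On an arbitrary Stein manifold, Firsova proved the Kupka-Smale theorem and showed that a generic foliation has only countably many non-contractible leaves \cite{Firsova2011}.  We show that minimality, ergodicity, transverse rigidity, and an abundance of cycles are generic on every Stein manifold.

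Our starting point is the method used by Arosio and L\'arusson for endomorphisms of Oka-Stein manifolds \cite{AL2021}, which goes back to Forn\ae ss and Sibony \cite{FS1997}.  An orbit that has left a large holomorphically convex compact set can be redirected by a perturbation that is small on that set, and Baire's theorem turns such perturbations into properties of a generic system.  To make \emph{every} leaf dense, we must redirect a whole compact family of leaves at once.  We do this by inserting poles with small residues along distant hypersurfaces and letting the leaves wind around them many times.

We use the following notation and terminology.  Throughout, $X$ is a connected Stein manifold of dimension $n=m+1\geq 2$, and $B_r$ is the open ball of radius $r$ about the origin in $\C^m$, with $B=B_1$.
\begin{itemize}
\item  We fix a holomorphic line bundle $E$ on $X$ and hermitian metrics on $X$ and $E$.  A \emph{field} is a holomorphic section of $TX\otimes E$ that is not identically zero.  Trivial $E$ gives ordinary vector fields.  Allowing all $E$ gives all singular holomorphic foliations by curves.
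\item  $\V$ is the space of fields and $\V^*$ is the subspace of fields without zeros, both with the compact-open topology.  They are $G_\delta$ subsets of a Fr\'echet space and thus Baire spaces.  We write $\W$ for either one.  A property is \emph{generic} if it holds on a residual subset of $\W$.
\item  $Z(\xi)$ is the zero set of a field $\xi$.  The \emph{leaves} of $\xi$ are those of the foliation that it defines on the connected manifold $X\setminus Z(\xi)$.
\item  Let $S$ and $S'$ be smooth, locally closed complex hypersurfaces transverse to $\xi$, and let $V\subset S$ be open.  A map $\kappa:V\to S'$ is a \emph{holonomy map} if there is a continuous map $\Gamma:V\times[0,1]\to X\setminus Z(\xi)$ such that each $\Gamma(y,\cdot)$ is a path in a leaf from $y$ to $\kappa(y)$.
\item  A \emph{transversal} is a holomorphic embedding $\tau$ of a neighbourhood of $\overline B_2$ into $X$ that is transverse to $\xi$ along $\overline B_2$.  Its centre is $\tau(0)$, and it lies in a set if $\tau(\overline B_2)$ does.  A holonomy map \emph{of $\tau$} is one with $S=S'=\tau(B_2)$, written in the coordinate $w\in B_2$.
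\item  $\exp v$ is the time-one map of a polynomial vector field $v$ on $\C^m$.  A compact set $D$ is \emph{$(v,r)$-admissible} if the trajectories of $v$ that start in $D$ stay in $B_r$ for all times in $[0,1]$.
\end{itemize}
Holonomy maps are locally biholomorphic.  Their compositions, and the inverses of injective ones, are again holonomy maps.  By continuous dependence in ordinary differential equations, they are \emph{stable}: if $D\subset V$ is compact, then every field whose direction is close enough to that of $\xi$ on a neighbourhood of $\Gamma(D\times[0,1])$ has a holonomy map near $D$ that is as close to $\kappa$ as we wish.

Here is the main result.

\begin{theorem}   \label{t:main}
A generic field $\xi$ in $\V$, and likewise a generic field $\xi$ in $\V^*$, satisfies the following.
\begin{enumerate}
\item[(a)]  Every leaf of $\xi$ is dense in $X$.
\item[(b)]  A measurable union of leaves has zero or full Lebesgue measure.
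\item[(c)]  Every biholomorphic germ $(S,x)\to(S',x')$ between hypersurfaces transverse to $\xi$ is, on some neighbourhood of $x$, a uniform limit of holonomy maps.
\item[(d)]  For every transversal, the derivatives of its holonomy maps at their fixed points are dense in $\mathrm{GL}_m(\C)$.  In particular, $\xi$ has hyperbolic cycles of every index.
\item[(e)]  Let $Y$ be a complex manifold with a nonsingular holomorphic foliation by curves.  Every homeomorphism $X\setminus Z(\xi)\to Y$ that takes leaves onto leaves is transversely holomorphic or transversely antiholomorphic.
\end{enumerate}
\end{theorem}

\begin{corollary}   \label{c:existence}
Every Stein manifold has a holomorphic vector field without zeros, all of whose leaves are dense.  For $1\leq k<n$, there is a nonsingular holomorphic foliation of $\C^n$ of dimension $k$ with all leaves dense.
\end{corollary}

\begin{remark}   \label{r:intro}
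(a)  For $X=\C^2$ and $\W=\V$, parts (a) and (b) are the theorem of \cite{GK2008}.  We know of no earlier result of this kind for general Stein manifolds, nor for fields without zeros, even on $\C^2$.  In part (e), the foliation of $Y$ need not be generic or close to that of $\xi$.

(b)  Deriving ergodicity and rigidity from flows in the closure of the holonomy pseudogroup is a strategy due to Ilyashenko, Shcherbakov, and Nakai in one transverse dimension, and to Loray and Rebelo in general (see \cite{IY2008, LR2003}).  Renormalisation by a contraction also comes from that work.  Our contribution is Theorem \ref{t:key}, which produces prescribed flows on many transversals at once by an arbitrarily small perturbation of an arbitrary field.

(c)  Besides Cartan's Theorems A and B and the Oka-Weil theorem, we need the following case of the Oka principle \cite[Theorem 5.4.4]{Forstneric2017}, and only for $\V^*$.

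Let $N$ be a holomorphic vector bundle on a Stein manifold $H$ and let $C\subset H$ be compact and holomorphically convex.  Suppose that $N$ has a continuous section without zeros that is holomorphic near $C$.  Then $N$ has holomorphic sections without zeros that approximate it uniformly on $C$.

(d)  The bundle $TX\otimes E$ has real rank $2n$ and $H^{2n}(X,\mathbb Z)=0$, so it has a continuous section without zeros.  By the Oka principle, $\V^*$ is not empty.  Thus Theorem \ref{t:main}(a) gives the first claim of Corollary \ref{c:existence}.  For the second, take such a foliation of $\C^{n-k+1}$ and multiply its leaves by $\C^{k-1}$.
\end{remark}

Theorem \ref{t:main} is proved in Section \ref{sec:proof}.  In Section \ref{sec:leaves}, we determine the conformal type of the leaves and count the cylinders among them, settling two questions raised in \cite{Firsova2011}.  In Section \ref{sec:real}, we show that no automorphism of $X$, and no real flow of a holomorphic vector field on $X$, has all its orbits dense.

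\section{Proof of the main theorem}
\label{sec:proof}

\noindent
All the perturbations that we need come from the following connecting lemma, which plays the part of the closing lemma in \cite{AL2021}.  It is important that the radii $r(\tau)$ are fixed before the finite family of transversals and the accuracy $\epsilon$ are chosen.

\begin{theorem}   \label{t:key}
Let $\xi\in\W$, and let $L\subset X$ and $K\subset L\setminus Z(\xi)$ be compact.  To every transversal $\tau$ in $L$ with centre in $K$, we can assign a number $r(\tau)\in(0,1)$ so that the following holds.

For $j=1,\ldots,s$, let $\tau_j$ be such a transversal (repetitions are allowed), $v_j$ a polynomial vector field on $\C^m$, and $D_j$ a $(v_j,r(\tau_j))$-admissible compact set.  Let $\epsilon>0$.  Then there is $\xi'\in\W$ with $\lvert\xi'-\xi\rvert<\epsilon$ on $L$, for which each $\tau_j$ is a transversal with a holonomy map $\kappa_j$, defined near $D_j$, such that
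\[ \lvert\kappa_j-\exp v_j\rvert<\epsilon \quad\textrm{on } D_j. \]
\end{theorem}

To prove it, we need a single function that detects the escape of all the leaves through~$K$.

\begin{lemma}   \label{l:escape}
Let $\xi$, $L$, and $K$ be as in the theorem.  There is $h\in\Hol(X)$ with $\lvert h\rvert<1$ on $L$, such that every leaf that meets $K$ contains a point where $\lvert h\rvert>2$.
\end{lemma}

\begin{proof}
First we show that no leaf has compact closure in $X$.  Suppose that $\Lambda$ is such a closure.  By Theorem A, there is $f\in\Hol(X)$ that vanishes on $Z(\xi)$ but not identically on $\Lambda$.  The maximum of $\lvert f\rvert$ on $\Lambda$ is attained at a point $y\notin Z(\xi)$.  The leaf through $y$ lies in $\Lambda$, so $f$ is a nonzero constant on it.  Its closure is therefore a compact union of leaves, disjoint from $Z(\xi)$.  A strictly plurisubharmonic function on $X$ attains its maximum on this set, contradicting the maximum principle on a leaf.

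Enlarge $L$ so that it is holomorphically convex.  The leaf through any $x\in K$ contains a point outside $L$, so there is a holomorphic function on $X$ whose modulus is less than $1$ on $L$ and greater than $1$ somewhere on that leaf.  By compactness, there are $f_1,\ldots,f_l\in\Hol(X)$ with $\lvert f_j\rvert<1$ on $L$, such that $K$ is covered by the open sets
\[ V_j=\{x\in X\setminus Z(\xi) : \lvert f_j\rvert>1 \textrm{ somewhere on the leaf through } x\}. \]
For $h\in\Hol(X)$, let $K(h)$ be the set of points in $K$ on whose leaves $\lvert h\rvert\leq 2$.  We construct $h_0=0,h_1,\ldots,h_l$ with $\lvert h_j\rvert<1$ on $L$ and
\[ K(h_j)\subset V_{j+1}\cup\cdots\cup V_l. \]
Then $K(h_l)=\varnothing$, as required.

Given $h_{j-1}$, we claim that $h_j=h_{j-1}+f_j^k$ will do for large $k$.  The bound on $L$ is clear.  If the inclusion fails for infinitely many $k$, then along a subsequence there are points $x_k\in K(h_{j-1}+f_j^k)$ converging to a point $x\in K$ outside $V_{j+1}\cup\cdots\cup V_l$.  Every point $y$ in the leaf through $x$ is a limit of points $y_k$ in the leaves through $x_k$, and
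\[ \lvert h_{j-1}(y_k)+f_j(y_k)^k\rvert\leq 2. \]
Hence $\lvert f_j(y)\rvert\leq 1$, so $x\notin V_j$.  Since $\lvert f_j(x)\rvert<1$, the maximum principle shows that $\lvert f_j\rvert<1$ on the whole leaf.  Thus $f_j(y_k)^k\to 0$ and $\lvert h_{j-1}(y)\rvert\leq 2$.  So $x$ lies in $K(h_{j-1})$ but in none of $V_j,\ldots,V_l$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:key}]
Take $h$ from Lemma \ref{l:escape}.

\smallskip\noindent
{\it Step 1: the radii.}  Let $\tau$ be a transversal in $L$ with centre in $K$.  On the leaf through $\tau(0)$, the function $h$ is not constant, so the zeros of $dh(\xi)$ are discrete.  Choose a smooth path $\gamma:[0,1]\to X$ in this leaf from $\tau(0)$ to a point $p$ with $\lvert h(p)\rvert>2$, such that $dh(\xi)\neq 0$ at $\gamma(t)$ for $t>0$.  Take $t_0\in(0,1)$ with $\lvert h\rvert<1$ on $\gamma([0,t_0])$.  The level sets of $h$ are transverse to $\xi$ along $\gamma([t_0,1])$.  Hence, for $w$ near $0$, there is a continuous family of paths $\Gamma(w,\cdot)$ in leaves, starting at $\tau(w)$, with $\Gamma(0,\cdot)=\gamma$ and
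\begin{equation}   \label{e:tube}
\lvert h(\Gamma(w,t))\rvert<1 \textrm{ for } t\leq t_0, \qquad h(\Gamma(w,t))=h(\gamma(t)) \textrm{ for } t\geq t_0.
\end{equation}

Near $p$ we have holomorphic coordinates $(z,w)$ in which $z=h$, the local leaves are the sets where $w$ is constant, and $\Gamma(w,1)=(h(p),w)$.  Trivialise $E$ there so that $\xi=\partial/\partial z$.  We take the coordinate neighbourhood to be Stein and Runge in $X$, for instance by intersecting $X$, properly embedded in affine space, with a small ball.  Choose a disc $\Delta\subset\{\lvert z\rvert>2\}$ about $h(p)$ and $r=r(\tau)\in(0,1)$ such that the neighbourhood contains the box $\overline\Delta\times\overline B_{2r}$ and $\Gamma$ is defined for $w\in B_{2r}$.  For every $c\in\Delta$, the slice $\{c\}\times\overline B_r$ is holomorphically convex in the neighbourhood and hence in $X$.

From now on, the objects associated to $\tau_j$ carry the index $j$.

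\smallskip\noindent
{\it Step 2: we may assume that $v_j$ has no zeros on $\overline B_{r_j}$.}  Choose a constant vector field $e\neq 0$ so large that $v_j+e$ has no zeros there.  By the Lie product formula,
\[ \Big(\exp\frac{v_j+e}{l}\circ\exp\frac{-e}{l}\Big)^l\to\exp v_j \quad\textrm{as } l\to\infty, \]
uniformly near $D_j$.  For large $l$, all the intermediate points lie in the interior of a fixed closed ball $D_j'\subset B_{r_j}$, which is admissible for $(v_j+e)/l$ and for $-e/l$.  Fix such an $l$ for which the error is less than $\epsilon/2$.  Since holonomy maps can be composed, we may replace $v_j$ by these two vector fields, $D_j$ by $D_j'$, and $\epsilon$ by a smaller number.

\smallskip\noindent
{\it Step 3: the residues.}  By Sard's theorem, we can choose distinct regular values $c_j\in\Delta_j$ of $h$ that lie on none of the curves $h\circ\gamma_1,\ldots,h\circ\gamma_s$.  The smooth hypersurfaces $H_j=h^{-1}(c_j)$ are mutually disjoint.  They miss $L$ and, by \eqref{e:tube}, all the paths $\Gamma_i(w,\cdot)$.

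We choose a holomorphic section $\eta_j$ of $TX\otimes E$ on $X$ whose $w$-component $\tilde v_j$ on the slice $\{c_j\}\times\overline B_{r_j}$ is close to $v_j$.  We take it so close that $D_j$ is admissible for $\tilde v_j$ and the time-one maps of $v_j$ and $\tilde v_j$ differ by less than $\epsilon/2$ on $D_j$.  The Oka-Weil theorem provides such a section.

When $\W=\V^*$, we choose $\eta_j$ with more care.  Since $X$ is Stein, $TX\otimes E=\C\xi\oplus N$ for a holomorphic subbundle $N$ of rank $m$.  Let $C\subset H_j$ be a closed ball slightly larger than the slice.  Over $C$, there is a unique section of $N$ with $w$-component $v_j$, and it has no zeros.  The only obstruction to extending it continuously to $H_j$ without zeros lies in $H^{2m}(H_j,C;\mathbb Z)$.  This group vanishes because $C$ is contractible and $H_j$ is a $2m$-manifold without compact components.  By Remark \ref{r:intro}(c), we can approximate the section on the slice by a holomorphic section of $N\vert_{H_j}$ without zeros.  We let $\eta_j$ be an extension of the latter to a holomorphic section of $N$ on $X$, given by Theorem B.

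\smallskip\noindent
{\it Step 4: the perturbation.}  Since $\lvert c_j\rvert>2$, there is a polynomial $P$ such that
\[ q(z)=e^{P(z)}(z-c_1)\cdots(z-c_s) \]
is as close to $1$ as we wish on the closed unit disc.  Fix $P$ so that $\lvert q(h)\xi-\xi\rvert<\epsilon/2$ on $L$.  For $\delta\in\C^*$, set
\[ \xi_\delta=q(h)\bigg(\xi+\delta\sum_{j=1}^s\frac{\eta_j}{h-c_j}\bigg). \]
This section is holomorphic on $X$, and $\lvert\xi_\delta-\xi\rvert<\epsilon$ on $L$ for small $\delta$.  As $\delta\to 0$, its direction converges to that of $\xi$, locally uniformly off $Z(\xi)\cup H_1\cup\cdots\cup H_s$.  In particular, each $\tau_j$ remains a transversal.

When $\W=\V^*$, the component of $\xi_\delta$ in $\C\xi$ is $q(h)\xi$, which vanishes only on the hypersurfaces $H_j$.  On $H_j$ we have $\xi_\delta=\delta q'(c_j)\eta_j\neq 0$.  Thus $\xi_\delta\in\W$ for small $\delta$ in both cases.

\smallskip\noindent
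{\it Step 5: the holonomy.}  Fix $j$.  Let $\sigma$ be the boundary of a closed disc in $\Delta_j$, centred at $c_j$ and containing no other $c_l$.  Join $h(p_j)$ to a point $z_0\in\sigma$ by a path in $\Delta_j$ that avoids $c_1,\ldots,c_s$, and use it to prolong the paths $\Gamma_j(w,\cdot)$ within the box, keeping $w$ constant.  The prolonged paths avoid all the hypersurfaces $H_l$.  For $\xi$, they define the identity map, in the coordinate $w$, from $\tau_j$ to the slice $\{z=z_0\}$.  By stability, $\xi_\delta$ has holonomy maps $\theta_\delta$ from $\tau_j$ to this slice and $\theta_\delta'$ in the opposite direction, both converging to the identity uniformly on $\overline B_{r_j}$ as $\delta\to 0$.

In the $j^\textrm{th}$ box, write $\eta_l=a_l\,\partial/\partial z+b_l\cdot\partial/\partial w$, so that $b_j(c_j,\cdot)=\tilde v_j$.  Over $\sigma$, the leaves of $\xi_\delta$ are the solutions of
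\[ \frac{dw}{dz}=\delta\sum_l\frac{b_l}{z-c_l}\bigg(1+\delta\sum_l\frac{a_l}{z-c_l}\bigg)^{-1}=\delta\sum_l\frac{b_l(z,w)}{z-c_l}+O(\delta^2). \]
During one turn around $\sigma$, a solution moves by $O(\delta)$.  By the residue theorem, the holonomy map of one turn is therefore
\[ R_\delta(w)=w+2\pi i\delta\,\tilde v_j(w)+O(\delta^2), \]
uniformly on $\overline B_{r_j}$.  Now take $\delta=1/(2\pi ik)$ with $k$ a large integer.  By the convergence of Euler's method, the $k^\textrm{th}$ iterate $R_\delta^k$ is defined on a fixed neighbourhood of $D_j$ and converges there uniformly to the time-one map of $\tilde v_j$.  So $\xi'=\xi_\delta$ and $\kappa_j=\theta_\delta'\circ R_\delta^k\circ\theta_\delta$ have the required properties for all $j$ once $k$ is large enough.
\end{proof}

We apply Baire's theorem as follows.  If $\mathscr A\subset\mathscr B$ are open subsets of $\W$ and $\mathscr A$ is dense in $\mathscr B$, then $\mathscr B\setminus\mathscr A$ is nowhere dense.  Given countably many such pairs, a generic field belongs to $\mathscr A$ whenever it belongs to the corresponding $\mathscr B$.

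\begin{proposition}   \label{p:minimal}
All leaves of a generic field in $\W$ are dense in $X$.
\end{proposition}

\begin{proof}
Fix a countable basis for the topology of $X$ consisting of nonempty relatively compact open sets, and let $U$ and $U'$ be two of them.  Let $\mathscr B$ be the open set of fields with no zeros on $\overline U$.  Let $\mathscr A\subset\mathscr B$ consist of the fields for which every leaf through $\overline U$ meets $U'$.  By stability and compactness, $\mathscr A$ is open.  It suffices to prove that it is dense in $\mathscr B$.

Take $\xi\in\mathscr B$.  Choose a connected open set $\Omega$, relatively compact in $X\setminus Z(\xi)$, that contains $\overline U$ and meets $U'$.  Let $K=\overline\Omega$, let $L\supset K$ be any compact set, and take the radii $r(\tau)$ from Theorem \ref{t:key}.  Call two points of $\Omega$ equivalent if one can be reached from the other by finitely many moves of the following two kinds:
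\begin{itemize}
\item  travelling along a path in $\Omega$ that lies in a leaf;
\item  jumping from $\tau(w)$ to $\tau(w')$, where $\tau$ is a transversal in $\Omega$ and $w,w'\in B_{r(\tau)}$.
\end{itemize}
Every point of $\Omega$ is the centre of a transversal $\tau$ in $\Omega$, and the local leaves through $\tau(B_{r(\tau)})$ fill a neighbourhood of it.  So the equivalence classes are open, and there is only one.

Given $x\in\overline U$, choose a sequence of moves from $x$ to $U'$.  Inserting constant paths, we may assume that each jump is preceded and followed by a path.  To each jump we associate its transversal $\tau$, the constant vector field $v=w'-w$, and a small $(v,r(\tau))$-admissible closed ball $D$ about $w$.  By stability along the paths, there are a neighbourhood $V_x$ of $x$ and $\epsilon_x>0$ with the following property.  If $\xi'$ is $\epsilon_x$-close to $\xi$ on $L$ and has, for each jump, a holonomy map of $\tau$ that is $\epsilon_x$-close to $\exp v$ on $D$, then every leaf of $\xi'$ through $V_x$ meets $U'$.

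Cover $\overline U$ by finitely many of the sets $V_x$ and apply Theorem \ref{t:key} to all their jumps together.  We obtain fields in $\mathscr A$ arbitrarily close to $\xi$ on $L$.
\end{proof}

The radii in Theorem \ref{t:key} may shrink as $L$ grows.  To obtain flows on a ball of fixed size, we first create a contraction and then use it as a magnifying glass.

\begin{proposition}   \label{p:flows}
A generic field in $\W$ has a transversal $\tau$ with the following property.  For every polynomial vector field $v$ and every $(v,1)$-admissible compact set $D$, the map $\exp v$ is a uniform limit on $D$ of holonomy maps of $\tau$ defined near $D$.
\end{proposition}

\begin{proof}
By Cauchy estimates, there is $\epsilon_0>0$ such that every holomorphic map $\kappa$ with
\begin{equation}   \label{e:contraction}
\lvert\kappa(w)-w/2\rvert<\epsilon_0 \quad\textrm{on } \overline B_{3/2}
\end{equation}
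is injective near $\overline B$, is a strict contraction of $\overline B$ into $B$, and maps $B$ onto a convex set.  Then $\kappa(B)$ is Runge in $B$, so $\kappa^{l+1}(B)$ is Runge in $\kappa^l(B)$ for all $l$.  Hence polynomials are dense in $\Hol(\kappa^l(B))$.

Fix a chart on $X$ and consider the countably many embeddings $\tau$ of $\overline B_2$ that are affine in this chart with coefficients in $\mathbb Q(i)$.  Let $\mathscr B_\tau$ be the open set of fields for which $\tau$ is a transversal with a holonomy map satisfying \eqref{e:contraction}.

The union of the sets $\mathscr B_\tau$ is dense in $\W$.  Indeed, any field $\xi$ has one of these embeddings $\tau$ as a transversal.  Apply Theorem \ref{t:key} with $K=\{\tau(0)\}$, a large set $L$, the vector field $v(w)=-(\log 2)w$, and $D=\overline B_{2t}$, where $t>0$ is rational and $2t<r(\tau)$.  For small $\epsilon$, the resulting field lies in $\mathscr B_{\tau'}$, where $\tau'(w)=\tau(tw)$.

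Now fix $\tau$, $v$, a $(v,1)$-admissible set $D$, and an integer $k\geq 1$.  Let $\mathscr A$ be the open set of fields in $\mathscr B_\tau$ for which $\tau$ has a holonomy map near $D$ that differs from $\exp v$ by less than $1/k$ on $D$.  We claim that $\mathscr A$ is dense in $\mathscr B_\tau$.  This will finish the proof, since it is enough to consider vector fields $v$ with coefficients in $\mathbb Q(i)$ and sets $D$ that are finite unions of closed balls with rational centres and radii.

Take $\xi\in\mathscr B_\tau$, with a holonomy map $\kappa$ as in \eqref{e:contraction}, and let $o\in B$ be the fixed point of $\kappa$.  Let $L$ be any compact set whose interior contains $\tau(\overline B_2)$ and the paths that define $\kappa$ on $\overline B_{3/2}$.  Apply Theorem \ref{t:key} with $K=\{\tau(o)\}$ to the transversal $w\mapsto\tau(o+w/2)$.  In the coordinate of $\tau$, it provides a ball $B'$ about $o$ within which time-one maps can be approximated.  Fix $l$ with $\kappa^l(\overline B)\subset B'$.

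Let $D'$ be a $(v,1)$-admissible compact neighbourhood of $D$.  Approximate the vector field $(\kappa^l)_*v$ on a large compact subset of $\kappa^l(B)$ by a polynomial vector field $u$.  If the approximation is good enough, then the trajectories of $u$ from $\kappa^l(D')$ stay in $\kappa^l(B)$ up to time $1$, and
\[ \lvert\kappa^{-l}\circ\exp u\circ\kappa^l-\exp v\rvert<1/(2k) \quad\textrm{on } D'. \]
Theorem \ref{t:key} gives $\xi'$, arbitrarily close to $\xi$ on $L$, with a holonomy map $\lambda$ of $\tau$ arbitrarily close to $\exp u$ on $\kappa^l(D')$.  By stability, $\xi'$ also has a holonomy map $\tilde\kappa$ arbitrarily close to $\kappa$.  As $l$ is fixed, the holonomy map $\tilde\kappa^{-l}\circ\lambda\circ\tilde\kappa^l$ is then defined near $D$ and shows that $\xi'\in\mathscr A$.
\end{proof}

No further perturbations are needed.  For the rest of this section, $\xi$ is any field that satisfies the conclusions of Propositions \ref{p:minimal} and \ref{p:flows}, and $\tau$ is as in Proposition \ref{p:flows}.  Since the leaves are dense, each of them meets $\tau(V)$ for every nonempty open set $V\subset B$.

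\begin{proposition}
The field $\xi$ satisfies part {\rm (b)} of Theorem \ref{t:main}.
\end{proposition}

\begin{proof}
Let $A$ be a measurable union of leaves and let $\chi$ be the characteristic function of $\tau^{-1}(A)$.  It is measurable by Fubini's theorem.  For $\lvert a\rvert<1/4$, the translation $w\mapsto w+a$ is a uniform limit on $\overline B_{3/4}$ of holonomy maps $\kappa_k$.  On $B_{1/2}$, these maps are eventually injective and their Jacobians converge uniformly to $1$.  Approximating $\chi$ in $L^1$ by continuous functions, we see that $\chi\circ\kappa_k\to\chi(\cdot+a)$ in $L^1(B_{1/2})$.

Since $\chi\circ\kappa_k=\chi$, we have $\chi(\cdot+a)=\chi$ almost everywhere on $B_{1/2}$ for all small $a$.  So $\chi$ is almost everywhere constant on $B_{1/2}$.  Every transverse hypersurface is locally mapped into $\tau(B_{1/2})$ by holonomy, so either $A$ or its complement is a null set.
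\end{proof}

\begin{proposition}
The field $\xi$ satisfies parts {\rm (c)} and {\rm (d)} of Theorem \ref{t:main}.
\end{proposition}

\begin{proof}
(c)  The germs that are limits of holonomy maps as in (c) are closed under composition.  They include the germs of holonomy maps and the germs of translations between points of $B$.  Since every leaf meets $\tau(B)$, it suffices to treat a germ $\phi$ that fixes $0$ in the coordinate of $\tau$.

Write $\phi=e^M\circ\psi$, where $M$ is a matrix and $\psi$ is tangent to the identity.  The germs $\phi_t(w)=e^{tM}\psi(tw)/t$, $0\leq t\leq 1$, fix $0$ and join the identity to $\phi$.  They form the flow of a time-dependent vector field $v_t$ that is holomorphic on a fixed ball about $0$ and continuous in $t$.  On a slightly smaller ball, approximate $v_t$ uniformly by vector fields that are polynomial in $w$ and piecewise constant in $t$.  By Gr\"onwall's inequality, on a fixed neighbourhood of $0$, the map $\phi$ is a uniform limit of finite compositions of maps $\exp v$, with all the trajectories involved staying in $B$.  Proposition \ref{p:flows} applies to each factor.

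(d)  Let $M\in\mathrm{GL}_m(\C)$ not have $1$ as an eigenvalue.  By (c), on any transversal, $w\mapsto Mw$ is a uniform limit of holonomy maps near $0$.  These eventually have fixed points converging to $0$, at which their derivatives converge to $M$.
\end{proof}

\begin{proposition}
The field $\xi$ satisfies part {\rm (e)} of Theorem \ref{t:main}.
\end{proposition}

\begin{proof}
A leaf meets a flow box in countably many plaques, so the given homeomorphism and its inverse locally take plaques into plaques.  It therefore induces a homeomorphism $\psi$ from a small ball $B_r$, in the coordinate of $\tau$, onto an open subset of a transversal in $Y$.  Choose the coordinate there so that $\psi(0)=0$.

If $\kappa$ is a holonomy map of $\tau$ with domain and image in $B_r$, then $\psi\circ\kappa\circ\psi^{-1}$ is a holonomy map in $Y$ and hence holomorphic.  Passing to uniform limits, we find that
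\[ T_a(y)=\psi(\psi^{-1}(y)+a) \qquad\textrm{and}\qquad \psi\circ M\circ\psi^{-1} \]
are holomorphic on a fixed neighbourhood of $0$, for all small $a\in\C^m$ and all complex matrices $M$ near the identity.  Being injective, they are biholomorphic onto their images.

To see that $\psi$ is smooth near $0$, we use the averaging argument of Bochner and Montgomery \cite{BM1945}.  Let $\beta\geq 0$ be a smooth function on $\C^m$ with integral $1$ and support close to $0$.  The holomorphic map $F=\int\beta(b)T_b\,db$ is close to the identity, so it is invertible near $0$.  Also,
\[ F(\psi(a))=\int\beta(b)\psi(a+b)\,db \]
is smooth in $a$.  Thus $\psi$ is smooth near $0$.

Let $\Lambda$ be the real derivative of $\psi$ at $0$.  From $\psi(\cdot+a)=T_a\circ\psi$ we get
\begin{equation}   \label{e:derivative}
d_a\psi=d_0T_a\circ\Lambda.
\end{equation}
So $\psi$ has constant rank near $0$, and since $\psi$ is injective, $\Lambda$ is invertible.  The map $\Lambda M\Lambda^{-1}$ is complex linear for all complex matrices $M$ near the identity, and hence for all $M$.  In other words, $J=\Lambda^{-1}i\Lambda$ commutes with every complex matrix.  So $J$ is a complex scalar, and $J^2=-1$ gives $J=\pm i$.  By \eqref{e:derivative}, $\psi$ is holomorphic or antiholomorphic on a neighbourhood $V$ of $0$.

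Every leaf meets $\tau(V)$.  Hence the transverse germ of the homeomorphism at any point is obtained from a germ of $\psi\vert_V$ by composing with holonomy maps on both sides, and it is of the same type.
\end{proof}

This finishes the proof of Theorem \ref{t:main}.

\section{Leaves of generic vector fields}
\label{sec:leaves}

\noindent
Firsova considered the space of all singular holomorphic foliations of $X$ by curves, with singular set of codimension at least 2, under the topology of uniform convergence on compact sets free of singular points.  She proved that for a generic foliation in this space, at most countably many leaves are topological cylinders and all the others are contractible \cite[Theorem 1.1]{Firsova2011}.  In the introduction to that paper, she predicted that there are infinitely many cylinders and that every leaf is hyperbolic.  For generic polynomial foliations, hyperbolicity is due to Glutsyuk \cite{Glutsyuk1994} and Lins Neto \cite{LinsNeto1994}.

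We prove hyperbolicity in the stronger sense of potential theory.  A Riemann surface has a Green function if and only if some compact subset $P$ has positive capacity, meaning that the Dirichlet integrals of the smooth compactly supported functions equal to $1$ on $P$ are bounded away from zero \cite[Theorem 5.1]{Grigoryan1999}.

\begin{theorem}   \label{t:Green}
Every leaf of a generic field in $\V$ or in $\V^*$ has a Green function.  In particular, every leaf is covered by the disc.
\end{theorem}

The idea is that two contractions draw a binary tree of bounded geometry on every leaf.  We then use the familiar comparison between the transience of a manifold and that of a graph (see \cite{Kanai1986, Lyons1983}), in a form that we prove directly.

\begin{proof}
Let $\xi$ and $\tau$ be as in Propositions \ref{p:minimal} and \ref{p:flows}, and let $D=\overline B_{1/2}$.  Take a unit vector $e\in\C^m$.  The maps $w\mapsto w/8\pm e/4$ are time-one maps of affine vector fields for which $\overline B_{3/4}$ is admissible.  Approximating them, we get holonomy maps $\kappa_1$ and $\kappa_2$ that map $D$ injectively onto disjoint subsets of $D$.  Let $\Gamma_1$ and $\Gamma_2$ be the corresponding families of paths.  Over $D$, they lie in a compact set $Q\subset X\setminus Z(\xi)$.

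Give the leaves the metric induced from $X$, and let $P(x,t)$ be the disc of radius $t$ about $x$ in the leaf through $x$.  Choose $t>0$ so small that the discs $P(x,3t)$, $x\in Q$, lie in flow boxes and are uniformly bi-Lipschitz to Euclidean discs.  Choose $0=t_0<\cdots<t_l=1$ such that the points $x_{ij}(y)=\Gamma_i(y,t_j)$ and $x_{i,j+1}(y)$ are at leafwise distance less than $t$, for all $i$, $j$, and $y\in D$.

Fix $i$ and $j$.  Holonomy is locally injective, so each point of $D$ has a neighbourhood on which the discs $P(x_{ij}(y),2t)$ lie in distinct plaques of one flow box and are thus mutually disjoint.  As $D$ is compact, the family of discs $P(x_{ij}(y),2t)$, $y\in D$, has bounded multiplicity.

Let $\mathscr L$ be a leaf and let $A=\{y\in D:\tau(y)\in\mathscr L\}$.  This set is nonempty and is mapped into itself by $\kappa_1$ and $\kappa_2$.  Let $u$ be a smooth real function on $\mathscr L$ with compact support, and let $\bar u(y)$ be its mean over $P(\tau(y),t)$ for $y\in A$.  By the Poincar\'e inequality, the square of the difference between the means of $u$ over $P(x_{ij}(y),t)$ and $P(x_{i,j+1}(y),t)$ is at most a constant times the Dirichlet integral of $u$ over $P(x_{ij}(y),2t)$.  Summing and using bounded multiplicity, we obtain
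\begin{equation}   \label{e:energy}
\sum_{y\in A}\sum_{i=1}^2\lvert\bar u(y)-\bar u(\kappa_i(y))\rvert^2\leq C\int_{\mathscr L}\lvert du\rvert^2, \qquad \sum_{y\in A}\bar u(y)^2\leq C\int_{\mathscr L}u^2,
\end{equation}
with $C$ independent of $u$.

Fix $y_0\in A$.  Its images under the $2^k$ compositions of length $k$ of $\kappa_1$ and $\kappa_2$ are distinct.  Let $s_k$ be the average of $\bar u$ over these points.  By \eqref{e:energy} and the Cauchy-Schwarz inequality, $s_k\to 0$ and
\[ \lvert s_k-s_{k+1}\rvert^2\leq 2^{-k-1}C\int_{\mathscr L}\lvert du\rvert^2. \]
It follows that $\bar u(y_0)^2=s_0^2\leq 6C\int_{\mathscr L}\lvert du\rvert^2$.  Hence the closure of $P(\tau(y_0),t)$ has positive capacity.
\end{proof}

\begin{corollary}
For a generic singular holomorphic foliation of $X$ by curves, in the sense of \cite{Firsova2011}, the conclusions of Theorems \ref{t:main} and \ref{t:Green} hold.  The cylindrical leaves form a countably infinite family, and every other leaf is biholomorphic to the disc.
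\end{corollary}

\begin{proof}
The open sets used in Propositions \ref{p:minimal} and \ref{p:flows} are defined by stable conditions on the direction of the field on compact sets without zeros.  The same conditions therefore define open sets of foliations.  The density statements carry over too.  Namely, every foliation is defined by a field $\xi$, for a suitable $E$, whose zero set is the singular set.  A field close to $\xi$ defines a nearby foliation after division by its divisorial zeros, and this foliation satisfies each of the conditions that the field satisfies.  So a generic foliation satisfies the conclusions of the two propositions, which are all that we used to prove Theorems \ref{t:main} and \ref{t:Green}.

In view of Firsova's theorem, it remains to show that there are infinitely many cylinders.  For a cylindrical leaf, the absolute values of the determinants of the linear holonomies of its loops form a cyclic, hence discrete, subgroup of $(0,\infty)$.  By Theorem \ref{t:main}(d), the union of these subgroups is dense, so there are infinitely many of them.
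\end{proof}

\section{Real time and discrete time}
\label{sec:real}

\noindent
In Problem 115 of the Scottish Book \cite{Mauldin2015}, Ulam asked whether a homeomorphism of Euclidean space can have a dense orbit, and whether all points but one can have dense orbits.  For the plane, Le Calvez and Yoccoz answered the second question in the negative \cite{LY1997}.  Holomorphic automorphisms of $\C^n$, $n\geq 2$, with a dense orbit are plentiful: they are generic among those that preserve volume \cite{AL2019, FS1997}.  After Theorem \ref{t:main}, one might hope to make all their orbits dense by a similar argument.  This is impossible.

In the following theorem, the orbit of a point is its full orbit, forward and backward.  For a flow, time runs over the maximal interval of existence.

\begin{theorem}   \label{t:Ulam}
Let $X$ be a Stein manifold of dimension at least $2$.  Let $(\phi_t)$ be either the iterates, $t\in\mathbb Z$, of a holomorphic automorphism of $X$, or the flow in real time of a holomorphic vector field on $X$, not necessarily complete.  Then the points whose orbits are not dense form a dense subset of $X$.
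\end{theorem}

The obstruction is a maximum principle for pairs of functions, which holds only in dimension at least $2$.

\begin{lemma}   \label{l:two}
Let $\rho_1$ and $\rho_2$ be smooth strictly plurisubharmonic functions near a point $p\in\C^n$, $n\geq 2$.  Then $\min(\rho_1,\rho_2)$ does not have a local maximum at $p$.
\end{lemma}

\begin{proof}
Take $p=0$.  By Taylor's formula, $\rho_1(z)\geq\rho_1(0)+\operatorname{Re}P(z)+c\lvert z\rvert^2$ near $0$, where $c>0$ and $P$ is a holomorphic polynomial with $P(0)=0$.  Since $n\geq 2$, there is a nonconstant holomorphic germ $g:(\C,0)\to(\C^n,0)$ with $P\circ g=0$.  Then $\rho_1\circ g>\rho_1(0)$ on a punctured neighbourhood of $0$.  The function $\rho_2\circ g$ is subharmonic and not constant near $0$, so it exceeds $\rho_2(0)$ at points arbitrarily close to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Ulam}]
Suppose that $U$ is a nonempty relatively compact open set such that every point of $\overline U$ has a dense orbit.  By compactness, there is a compact set $C$ such that every point of $\overline U$ is joined to $U$ by a forward or backward orbit segment in $C$.  Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $X$ and let $R=\max_C\rho$.

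Consider one dense orbit.  It has no interior, so its $\alpha$- and $\omega$-limit sets cover $X$.  One of them thus contains a point of the orbit and, being closed and invariant, equals $X$.  Hence the orbit visits $\{\rho>R\}$, $U$, and $\{\rho>R\}$ again, in this order, within some time interval of length $T$.

Let $M\in(R,\infty]$ be the supremum of
\[ \mu(x,a,b)=\min\big(\rho(\phi_{-a}(x)),\rho(\phi_b(x))\big) \]
over all $x\in\overline U$ and all times $a,b\geq 0$ with $a+b\leq T$ for which $\phi_{-a}(x)$ and $\phi_b(x)$ are defined.  We claim that $M$ is attained.  In discrete time this is clear.

For a flow, take a sequence $(x_k,a_k,b_k)$ with values $\mu_k>R$ tending to $M$, and pass to a subsequence converging to $(x,a,b)$.  If $M=\infty$, then the orbit of $x$ is defined neither on all of $[0,T]$ nor on all of $[-T,0]$, for otherwise $(\mu_k)$ would be bounded.  The orbit then tends to infinity in both directions, so it is closed in $X$ and not dense.  This is impossible, so $M<\infty$.  Replace $a_k$ and $b_k$ by the first backward and forward times at which $\rho$ reaches $\mu_k$.  The resulting orbit segments lie in the compact set $\{\rho\leq M\}$, so a subsequence converges to an orbit segment that realises $M$.

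Now let $\mu(x,a,b)=M$.  There is $t$ such that $x'=\phi_t(x)\in U$ and $\rho\leq R$ on the orbit segment from $x$ to $x'$.  Since $M>R$, we have $-a<t<b$.  Put $a'=a+t$ and $b'=b-t$.  Then $a'+b'\leq T$ and $\mu(x',a',b')=M$.  As $x'$ is an interior point of $\overline U$, the function
\[ \min(\rho\circ\phi_{-a'},\rho\circ\phi_{b'}) \]
has a local maximum at $x'$.  The maps $\phi_{-a'}$ and $\phi_{b'}$ are biholomorphic near $x'$, so this contradicts Lemma \ref{l:two}.
\end{proof}

\begin{remark}
Neither hypothesis on $X$ can be dropped.  Compact complex tori have translations and linear flows with all orbits dense.  An elliptic curve with a point removed is Stein, and all real orbits of a constant vector field of irrational slope on it are dense.
\end{remark}

The proof of Theorem \ref{t:Ulam} uses the fact that two points suffice to enclose an interval of time, which fails in complex time.  On the other hand, the perturbations in Theorem \ref{t:key} give no control over completeness.  The following case thus remains undecided.

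\smallskip\noindent
{\bf Question.}  Is there a Stein manifold of dimension at least 2 with a holomorphic action of $\C$ all of whose orbits are dense?

\end{document}
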